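\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\K{\mathbb K}
\def\E{\mathbb E}
\def\1{\mathbf 1}

\title{A near-quadratic bound for distinct angles in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $N$ points in the plane, at most $99\%$ of which lie on any one line or circle, determine $\Omega(N^{2-\epsilon})$ distinct angles at a single vertex. The exponent $2$ is best possible.

More generally, if every line and circle misses $m$ of the points, then some vertex has $\Omega(Nm^{1-\epsilon})$ angles. It follows that, two explicit families apart, every $N$-point set determines $\Omega(N^{13/10-\epsilon})$ angles. Neither convex position nor any order assumption is needed.

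The proof is an induction on the exponent, in which the average arithmetic height of an angle is bounded from below and from above.
\end{abstract}

\maketitle

\section{Introduction}
If $N$ points in $\R^2$ are far from lying on one line or circle, must they determine about $N^2$ distinct angles? Some such hypothesis is needed. A regular polygon, with or without its centre, has $O(N)$ angles. So does a collinear set which an outside point sees in equally spaced directions, taken together with that point and its mirror image. We call a set \emph{exceptional} if it is contained in the union of a circle and its centre, or in the union of a line and two points symmetric about it. Nor can one ask for more than $N^2$, since the points $(j,j^2)$, $1\le j\le N$, span only $O(N)$ directions.

We write $A_x(P)$ for the set of angles $\angle pxq\in(0,\pi)$ with $p,q\in P$, and call the vertex $x$ a \emph{pin}. The symbols $O,\Omega,\ll,\gg$ have their usual meaning. Their constants are absolute, except that they may depend on $\epsilon$ where it appears.

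The problem goes back to Corr\'adi, Erd\H os and Hajnal; see \cite{BRW} for its history. Konyagin, Passant and Rudnev \cite{KPR} studied sets satisfying an order assumption, which holds in convex position. They proved that if such a set has $KN$ angles, then either $K\gg N^{1/4}$ or some circle contains $\Omega(N/K)$ of its points. From this they obtained $\Omega(N^{5/4})$ angles when the set is not exceptional. Roche-Newton \cite{RN} proved the bound $\Omega(N^{1+1/28})$ for Cartesian squares. For arbitrary sets, the best result we know of is due to Bhowmick, Roche-Newton and Warren \cite{BRW}: a large non-exceptional set has a pin with $N^{1+c}$ angles. Their constant $c>0$ is small and unspecified, and comes from the weak polynomial Freiman--Ruzsa theorem and the subspace theorem.

Much more is expected. It is asked in \cite{KPR} whether the two examples above account for all sets with fewer than $N^{2-\epsilon}$ angles. Ascoli et al.\ \cite{Asc} conjectured the bound $\Omega(N^2)$ for sets in \emph{general position}, with no three points on a line and no four on a circle. Such sets can have $O(N^2)$ angles \cite{Fl}.

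Our main result is the following.

\begin{theorem}\label{t:main}
Let $P\subset\R^2$ have $N$ points, and suppose that every line and every circle misses at least $m\ge1$ of them. Then for every $\epsilon>0$ there is $x\in P$ with
\[|A_x(P)|\gg Nm^{1-\epsilon}.\]
In particular, if an $N$-point set determines $KN$ distinct angles, then all but $O(K^{1+\epsilon})$ of its points lie on one line or circle.
\end{theorem}

Up to the $\epsilon$, this is sharp both for $m=1$ and for $m=\Omega(N)$. Compared with the dichotomy of \cite{KPR}, it has no order assumption, the threshold $N^{1/4}$ for $K$ becomes $N^{1-\epsilon}$, and the line or circle contains almost all of the points. Combining it with a known convexity estimate gives a bound for all non-exceptional sets.

\begin{theorem}\label{t:unc}
If an $N$-point set $P\subset\R^2$ is not exceptional, then for every $\epsilon>0$ there is $x\in P$ with $|A_x(P)|\gg N^{13/10-\epsilon}$.
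\end{theorem}

\begin{corollary}
Let $P\subset\R^2$ have $N\ge5$ points.
\begin{enumerate}
\item If no line or circle contains more than $0.99N$ points of $P$, for instance if $P$ is in general position, then $P$ determines $\Omega(N^{2-\epsilon})$ angles.
\item If $P$ is in convex position and is not contained in the union of a circle and its centre, then $P$ determines $\Omega(N^{13/10-\epsilon})$ angles.
\end{enumerate}
\end{corollary}

The centre has to be mentioned in (2), because a short arc of a regular polygon together with the centre is in convex position.

\subsection{Discussion}
Our strategy is modelled on OpenAI's proof of the weak pinned distance theorem \cite{OAI}. From there we take the passage to a number field, the use of the product formula for the coordinates $z$ and $\bar z$, and the following plan. Small clusters of points, with respect to any absolute value, are negligible because they would otherwise give a smaller counterexample; once they are negligible, all large subsets are equidistributed. No result of \cite{OAI} is used.

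Angles raise three further difficulties. First, having few angles is a condition on quadruples of directions, and it does not partition the set into fibres. We use $\Lambda(4)$ constants to pass it to small clusters. Second, a direction is a quotient $(z-z')/(\bar z-\bar z')$, as in \cite{BRW}, so clusters in the two coordinates can cancel. On a circle they cancel completely. We therefore obtain equidistribution from the determinant of the matrix of directions. This is a L\"owner matrix \cite{Lo}, and lines and circles are exactly what makes it degenerate. Third, the angles between two sets need not determine them up to similarity, so we may have to deform the sets to bring their heights down to those of the angles.

For Theorem \ref{t:unc} it remains to treat sets with most points on a line or circle. Here we follow \cite[Section 3]{KPR} and \cite{BRW}, and use a theorem of Stevens and Warren \cite[Corollary 8]{SW}.

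\begin{theorem}\label{th:conv}
If $B\subset\R$ is finite and $f$ is strictly convex or strictly concave on an interval containing $B$, then $|B-B|+|f(B)-f(B)|\gg|B|^{13/10-\epsilon}$.
\end{theorem}

\paragraph{\textbf{Limitations}}
We do not remove the $\epsilon$ from the conjecture of \cite{Asc}, and we do not answer the question of \cite{KPR} for sets with all but $N^{1-c}$ points on a line or circle. The exponent $13/10$ comes only from Theorem \ref{th:conv}, and any improvement of that estimate (see \cite{Bl}) passes to Theorem \ref{t:unc}.

\section{Proof of Theorem \ref{t:main}}

We first state a bipartite form of the theorem, Proposition \ref{p:ind}, which is suited to induction. For a counterexample to the inductive step we then prove incompatible lower and upper bounds on the average height of an angle. Finally we deduce the theorem. All lemmata are proved in Section \ref{s:lem}. \emph{In this section and in Section \ref{s:lem}, lines count as circles.}

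\subsection{Definitions}
Equality of angles, collinearity and co-circularity are semialgebraic conditions over $\Q$. By the Tarski--Seidenberg principle we may thus assume that all points have real algebraic coordinates. Let $z_p\in\C$ represent the point $p$, let $w_p=\bar z_p$, and put
\begin{equation}\label{e:alpha}
u(x,p)=\frac{z_x-z_p}{w_x-w_p},\qquad \alpha_x(p,q)=\frac{u(x,p)}{u(x,q)}.
\end{equation}
Then $\alpha_x(p,q)=\exp(\pm2i\angle pxq)$, so $\alpha_x$ takes at most $2|A_x(P)|+1$ values on $P\setminus\{x\}$. We also call these values angles. Four distinct points satisfy $\alpha_x(p,q)=\alpha_{x'}(p,q)$ if and only if they are co-circular.

For a finitely supported function $f\ge0$ on points other than $x$, let
\[\|f\|_x^4=\sum_\alpha\Big(\sum_{\alpha_x(p,q)=\alpha}f(p)f(q)\Big)^2.\]
This is the sum of $f(p_1)f(p_2)f(p_3)f(p_4)$ over the solutions of
\begin{equation}\label{e:quad}
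u(x,p_1)u(x,p_2)=u(x,p_3)u(x,p_4).
\end{equation}
So $\|f\|_x$ is the $L^4$ norm of a trigonometric polynomial on the dual of the group generated by the $u(x,p)$. By H\"older's inequality, the sum of $\prod f_i(p_i)$ over \eqref{e:quad} is at most $\prod\|f_i\|_x$. Let $\Lambda_x(B)$ be the maximum of $\|f\|_x^4$ over $f\ge0$ supported on $B$ with $\sum f(p)^2\le1$. The triangle and Cauchy--Schwarz inequalities give
\begin{equation}\label{e:union}
\Lambda_x(B_1\cup\dots\cup B_k)\le k^2\max_i\Lambda_x(B_i),\qquad\Lambda_x(B)\le|B|^2.
\end{equation}

We keep track of co-circular pins by a weight on pairs.

\begin{definition}
Let $X$ (the pins) and $Y$ be disjoint nonempty finite point sets, and let $\omega\ge0$ be a symmetric function on pairs of distinct pins. For $A\subseteq X$, let $\omega(A)$ be its sum over ordered pairs in $A$. For $M\ge1$, the triple $(X,Y,\omega)$ is \emph{$M$-admissible} if $\omega(A)\ge|A|^2$ for every set $A$ of at least $M$ pins lying on a circle which meets $Y$.
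\end{definition}

\begin{proposition}\label{p:ind}
For every $s\in(0,2]$ there are $\eta\in(0,1]$ and $C\geq 1$, depending only on $s$, with the following property. If $(X,Y,\omega)$ is $M$-admissible and $|X|\ge|Y|$, then there are sets $B_x\subseteq Y$, $x\in X$, with
\[\Lambda_x(B_x)\le CM^2|Y|^s,\qquad\sum_{x\in X}|B_x|\ge\Big(\eta-\frac{\omega(X)}{|X|^2}\Big)|X||Y|.\]
\end{proposition}

For $s=2$ take $B_x=Y$. Let $J$ be a large absolute integer, to be chosen, and let $\kappa=5^{-J-3}$. We show that the statement for $s$ implies the statement for $s'=s-\kappa s^2/2$. The iterates of $s\mapsto s'$ tend to zero, so this proves the proposition.

Suppose that the statement holds for $s$, with constants $\eta,C$, and fails for $s'$. For $k=1,2,\dots$ take a counterexample for $s'$ with constants $1/k$ and $k$, and put
\[n=|Y|,\qquad L=M^2n^{s'}\ge n^{s/2}.\]
The notation $o(\cdot)$ refers to this sequence, and we work far enough along it. By \eqref{e:union} we have $kL<n^2$, so $n\to\infty$ and $M=o(n)$. Pass to a random set of $n$ pins; this does not increase $\omega(X)/|X|^2$ in expectation. By Markov's inequality we may then discard $o(n)$ pins so that, uniformly in $x\in X$,
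\begin{equation}\label{e:counter}
\max\{|B|:B\subseteq Y,\ \Lambda_x(B)\le L\}=o(n),\qquad\sum_{x'\in X\setminus\{x\}}\omega(x,x')=o(n).
\end{equation}
These properties, like admissibility, pass to subsets of $X$ and $Y$.

\paragraph{\textbf{Heights}}
See \cite[Chapter 1]{BG} for the following facts. For a place $v$ of a number field $\K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\Q$. We write $\int\phi_v\,dv$ for $\sum_v\phi_v[\K_v:\Q_v]/[\K:\Q]$. Put $\iota_v=1$ at infinite places and $\iota_v=0$ at finite ones, so that $\int\iota_v\,dv=1$. At an infinite place we regard $\K$ as a subfield of $\C$. The height of $\alpha\in\K$ is $h(\alpha)=\int\log^+|\alpha|_v\,dv$. For $\alpha\ne0$ the product formula says that
\[\int\log|\alpha|_v\,dv=0,\qquad\text{and hence}\qquad\int\big|\log|\alpha|_v\big|\,dv=2h(\alpha).\]
We have $h(\alpha\gamma^{\pm1})\le h(\alpha)+h(\gamma)$ and $h(\alpha\pm\gamma)\le h(\alpha)+h(\gamma)+\log2$. No constant below depends on $\K$.

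\begin{definition}
A \emph{model} assigns algebraic numbers $z_a,w_a$ to each $a\in X\cup Y$ so that $z$ and $w$ are both injective, and \eqref{e:alpha} gives the true value of $\alpha_x(p,q)$ for all $x\in X$ and $p,q\in Y$. We do not require $w_a=\bar z_a$. Given a model and $Y'\subseteq Y$, put
\[h(a)=1+h(z_a)+h(w_a),\qquad H(Y')=\E_xh(x)+\E_ph(p),\qquad U(Y')=\E_{x,p,q}\,h(\alpha_x(p,q)),\]
where $x\in X$ and $p,q\in Y'$ are uniform and independent.
\end{definition}

We take $\K$ to contain all coordinates of the model. Geometric words, such as co-circular, always refer to the true positions. In Sections \ref{s:low} and \ref{s:up} and their lemmata, the constants in $O,\Omega,\ll,\gg$ do not depend on $s$ or $J$.

\subsection{Lower bound: Recovering points from angles}\label{s:low}

\begin{proposition}\label{p:low}
One can replace $X$ and $Y$ by subsets of size $\Omega(n)$ such that
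\begin{equation}\label{e:sep}
\text{a circle meeting both $X$ and $Y$ contains at most $n^{3/4}$ points of $X\cup Y$,}
\end{equation}
and then choose a model such that $U(Y')\gg H(Y')$ whenever $Y'\subseteq Y$ and $|Y'|=(1-o(1))|Y|$.
\end{proposition}

We need two lemmata. The first is standard.

\begin{lemma}\label{l:point}
Consider a family of polynomials in two variables, of degree $O(1)$, whose coefficients are algebraic of height at most $h_1$. In each irreducible component of their common zero set, the algebraic points with coordinates of height $O(h_1+1)$ are Zariski dense.
\end{lemma}

\begin{lemma}\label{l:one}
If \eqref{e:sep} holds and $|X|,|Y'|\gg n$, then $U(Y')\gg1$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:low}]
\emph{Step 1: choosing subsets.} Call a circle rich if it has more than $n^{3/4}$ points of $X\cup Y$. Two circles share at most two points, so there are $O(n^{1/4})$ rich circles. Delete the $O(n^{1/2})$ points lying on two of them. By admissibility and \eqref{e:counter}, a circle meeting $Y$ has $o(n)$ pins. Hence only $o(n^2)$ pairs in $X\times Y$ share a rich circle. For each rich circle toss a coin, and delete either its points in $X$ or its points in $Y$. A pair not sharing a rich circle survives with probability at least $1/4$. So some outcome has $|X||Y|\ge n^2/5$, and \eqref{e:sep} holds.

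Let $D$ be the absolute constant arising in Step 3. If a complex polynomial of degree at most $D$ vanishes on at least a quarter of $X$ but not on all of it, replace $X$ by the subset where it vanishes. This enlarges the space of such polynomials vanishing on $X$, so it can be repeated only $O(1)$ times. Do the same for $Y$. Now
\begin{equation}\label{e:gen}
\text{a polynomial of degree at most $D$ vanishing on half of $X\times Y$ vanishes on $X\times Y$.}
\end{equation}
Indeed, for at least a third of the pins $x$ it vanishes on a quarter of $\{x\}\times Y$, hence on all of $\{x\}\times Y$. It therefore vanishes on each $X\times\{p\}$.

\emph{Step 2: two linear systems.} Let $x\in X$ and let $p_1,p_2,p_3\in Y$ be distinct. In any model, the numbers $Z=1/(z_x-z_{p_1})$ and $W=1/(w_x-w_{p_1})$ satisfy
\begin{equation}\label{e:res}
(z_{p_j}-z_{p_1})Z-\alpha_x(p_j,p_1)(w_{p_j}-w_{p_1})W=1-\alpha_x(p_j,p_1),\qquad j=2,3.
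\end{equation}
In the true coordinates this system is singular only if $\alpha_x(p_2,p_3)=\alpha_{p_1}(p_2,p_3)$, that is, if $x,p_1,p_2,p_3$ are co-circular. Similarly, for $x_1,x_2\in X$ and $p,p_1\in Y$, the numbers $z_p,w_p$ satisfy
\begin{equation}\label{e:int}
z_{x_i}-z_p=\alpha_{x_i}(p,p_1)\,u(x_i,p_1)\,(w_{x_i}-w_p),\qquad i=1,2.
\end{equation}
In the true coordinates this system is singular only if $x_1,x_2,p$ are collinear.

\emph{Step 3: choosing the model.} Let $h_0$ be least such that $h(\alpha_x(p,q))\le h_0$ for at least $99\%$ of the triples in $X\times Y^2$. Given $x_1,x_2\in X$ and $p_1,p_2,p_3\in Y$, call $(x,p)\in X\times Y$ \emph{tame} if $x$ is off the circle $p_1p_2p_3$, if $p$ is off the line $x_1x_2$, and if the nine angles
\begin{equation}\label{e:nine}
\alpha_{x'}(p',p_1),\qquad x'\in\{x_1,x_2,x\},\quad p'\in\{p_2,p_3,p\},
\end{equation}
have height at most $h_0$. By \eqref{e:sep} and the union bound, we can fix five distinct points $x_1,x_2,p_1,p_2,p_3$, with $x_1,x_2$ off the circle $p_1p_2p_3$, for which at least half of all pairs are tame. The final sets are obtained by deleting the $o(n)$ pins on that circle and the $o(n)$ points of $Y$ on the line $x_1x_2$.

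After a similarity, the true coordinates $(z,w)$ of $p_1,p_2,p_3$ are $(0,0),(1,1),\mathbf t_0$. Replace $\mathbf t_0$ by a variable $\mathbf t\in\C^2$, keeping the angles fixed. Define coordinates for each retained pin by \eqref{e:res}, and then for each retained point of $Y$ by \eqref{e:int}. These are rational functions of $\mathbf t$, and at $\mathbf t_0$ they are regular and take the true values. They form a model provided that the denominators are nonzero, $z$ and $w$ are injective, and
\[(z_x-z_p)w_x=\alpha_x(p,p_1)(w_x-w_p)z_x\]
for all retained $x,p$. Clearing denominators turns the last equation into $G_{x,p}(\mathbf t)=0$, where $G_{x,p}$ is a fixed integer polynomial in $\mathbf t$ and the nine numbers \eqref{e:nine}.

Let $V$ be an irreducible component, through $\mathbf t_0$, of the common zero set of the $G_{x,p}$ with $(x,p)$ tame. Fix $\mathbf t\in V$. Express \eqref{e:nine} by \eqref{e:alpha} and clear the denominators, none of which vanishes on $X\times Y$. Then $G_{x,p}(\mathbf t)=0$ becomes a polynomial equation in the true coordinates of $x$ and $p$, of degree at most an absolute constant $D$. It holds for tame pairs, so by \eqref{e:gen} it holds for all pairs.

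Hence $V$ has a Zariski open subset, containing $\mathbf t_0$, whose algebraic points give models. We shrink it so that every system \eqref{e:res} or \eqref{e:int}, for any choice of retained points, which is nonsingular at $\mathbf t_0$ stays nonsingular. By Lemma \ref{l:point} this open set has a point of height $O(h_0+1)$. We take the corresponding model.

\emph{Step 4: bounding $H$.} Call a point \emph{low} if it belongs to a tame pair. Low points have height $O(h_0+1)$, and they make up at least half of $X$ and half of $Y$. Let $x$ be any pin. By \eqref{e:sep}, with probability at least $1/9$ three random points of $Y'$ are distinct, low, and not co-circular with $x$. Solving \eqref{e:res} for such triples and averaging gives
\[h(x)\ll1+h_0+\E_{p,q\in Y'}\,h(\alpha_x(p,q)).\]
In the same way \eqref{e:int}, with two random pins and a random point of $Y'$, gives for every $p\in Y'$
\[h(p)\ll1+h_0+\E_{x\in X,\,q\in Y'}\,h(\alpha_x(p,q)).\]
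Thus $H(Y')\ll1+h_0+U(Y')$. At least $1\%$ of the triples used to define $h_0$ have height at least $h_0$, and only $o(n^3)$ triples have since been lost. So $h_0\ll U(Y')$, and Lemma \ref{l:one} completes the proof.
\end{proof}

\subsection{Upper bound: Small clusters and equidistribution}\label{s:up}
We keep the sets and the model given by Proposition \ref{p:low}.

\begin{proposition}\label{p:up}
Let $0<\delta<1$. If $J$ is large enough in terms of $\delta$ alone, then there is $Y'\subseteq Y$ with $|Y'|=(1-o(1))|Y|$ and $U(Y')\ll\delta H(Y')$.
\end{proposition}

\subsection*{Choosing the subset}
Order $Y$ by nondecreasing height. The first half of \eqref{e:counter} is used only through the next lemma.

\begin{lemma}\label{l:weak}
There are sets $W_x\subseteq Y$, of size $o(n)$ uniformly in $x\in X$, with the following property. Let $Y'$ be an initial segment of $Y$, let $B\subseteq Y'\setminus W_x$ and let $B'\subseteq Y'$. Suppose that every solution of \eqref{e:quad} in $Y'$ with $p_1\in B$ has one of $p_2,p_3,p_4$ in $B'$. Then
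\[|B|\le9(\log n)^2\big(\Lambda_x(B)/L\big)^{1/2}|B'|.\]
\end{lemma}

A few points might carry most of the height, so we need the sets $W_x$ to be small in a weighted sense too. The rising sun argument achieves this. Let $\psi(p)$ be the proportion of pins $x$ with $p\in W_x$, and choose $\sigma>0$ with $\sigma=o(1)$ and $\E_p\psi(p)\le\sigma^2$. Let $Y'$ be an initial segment maximising $\sum_{p\in Y'}(\sigma-\psi(p))$. Comparison with $Y$ gives $|Y'|\ge(1-\sigma)|Y|$. Comparison with shorter segments shows that $\psi$ has mean at most $\sigma$ on every final segment of $Y'$. As $h$ is positive and nondecreasing, $\sum_{Y'}\psi h\le\sigma\sum_{Y'}h$.

For the rest of this subsection we write $Y,H,U$ for $Y',H(Y'),U(Y')$. We have shown that
\begin{equation}\label{e:weak}
\E_{x,p}\,\1_{p\in W_x}\big(H+h(x)+h(p)\big)=o(H).
\end{equation}

\subsection*{Small clusters}
Let $\langle z\rangle_v$ be $\max(1,|z|_v)$ at finite places and $(1+|z|_v^2)^{1/2}$ at infinite ones. The chordal distance $d_v(z,z')=|z-z'|_v/(\langle z\rangle_v\langle z'\rangle_v)$ is at most $1$. It is an ultrametric at finite places, and the Euclidean distance on a sphere in $\R^3$ at infinite ones. By the product formula, for distinct $a,a'\in X\cup Y$,
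\begin{equation}\label{e:chord}
\int\log\frac1{d_v(z_a,z_{a'})}\,dv=\int\log\big(\langle z_a\rangle_v\langle z_{a'}\rangle_v\big)\,dv\ll h(a)+h(a'),
\end{equation}
and likewise for $w$. Define
\[b_v(x,p)=\log|u(x,p)|_v-\log\frac{\langle z_x\rangle_v}{\langle w_x\rangle_v}=\log\frac{d_v(z_x,z_p)\langle z_p\rangle_v}{d_v(w_x,w_p)\langle w_p\rangle_v},\]
so that $\int|b_v(x,p)|\,dv\ll h(x)+h(p)$. For $\tau\ge0$ let $S_x(v,\tau)=\{p\in Y:|b_v(x,p)|>\tau\}$.

Put $\beta_0=n^{-\kappa s}$, and let $\tau_v(x)$ be the least $\tau\ge0$ with $|S_x(v,\tau)|\le\beta_0n$. Markov's inequality gives
\begin{equation}\label{e:tau}
\int\tau_v(x)\,dv\ll\frac{H+h(x)}{\beta_0}.
\end{equation}
The part of the height carried by small level sets is
\[\xi(x,p)=\int\xi_v(x,p)\,dv,\qquad\text{where}\quad\xi_v(x,p)=\max\big(0,|b_v(x,p)|-\tau_v(x)\big).\]
We use the inductive hypothesis to show that it is negligible. The following lemma lets us group together pins with nearly equal level sets.

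\begin{lemma}\label{l:pack}
For each $\theta\in(0,1)$ there is $k$, depending only on $\theta$, with the following property. For any $v,\tau$ and $B\subseteq Y$, a set of pins whose sets $S_x(v,\tau)\cap B$ pairwise differ in more than $\theta|B|$ elements has at most $k$ members.
\end{lemma}

\begin{proposition}\label{p:small}
$\E_{x,p}\,\xi(x,p)=o(H)$.
\end{proposition}

\begin{proof}
Fix $v$ and $\tau\ge0$, and write $S_x=S_x(v,\tau)$ and $\rho=e^{-\tau/2}$. If $p\in S_x$, then $\langle z_p\rangle_v>1/\rho$, or $d_v(z_x,z_p)<\rho$, or one of these holds for $w$. We cover such pairs $(x,p)$ by \emph{boxes} $A\times B$, of two kinds for each coordinate.

The box of the first kind is $X\times\{p:\langle z_p\rangle_v>1/\rho\}$. For the second kind, partition $X$ into nonempty sets $A$ according to the position of $z_x$. Use open $d_v$-balls of radius $\rho$ if $v$ is finite, and a grid of cubes of side $\rho$ in $\R^3$ if $v$ is infinite. Let $B$ consist of the $p\in Y$ with $d_v(z_x,z_p)<\rho$ for some $x\in A$. Counting both coordinates, each pin belongs to four of the sets $A$.

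We claim that
\begin{equation}\label{e:boxes}
\iint\sum_{\rm boxes}(|A|+|B|)|B|\,d\tau\,dv\ll n^2H,\qquad\iint\sum_{\rm boxes}\frac{|B|\,\omega(A)}{|A|+|B|}\,d\tau\,dv=o(n^2H).
\end{equation}
For the first kind this holds since $\iint|B|\ll nH$ and $\omega(X)=o(n^2)$. For the second kind, two distinct points $a,a'$ lie together in $O(1)$ of the sets $A\cup B$, and in none unless $d_v(z_a,z_{a'})\le4^{\iota_v}\rho$. By \eqref{e:chord}, the number of such sets has integral $O(h(a)+h(a'))$. The first estimate follows because $(|A|+|B|)|B|$ is at most the number of ordered pairs of distinct points in $A\cup B$. The second follows because $\sum\omega(x,x')(h(x)+h(x'))=o(n^2H)$ by \eqref{e:counter}.

Now fix $\theta\in(0,1)$, with $k$ as in Lemma \ref{l:pack}, and consider one box. Let $A^*$ be the set of $x\in A$ with $|S_x|\le\beta_0n$. A maximal family as in the lemma splits $A^*$ into at most $k$ classes $A_i$, each with a set $T_i\subseteq B$ such that
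\[|T_i|\le\beta_0n,\qquad|(S_x\cap B)\,\triangle\,T_i|\le\theta|B|\quad(x\in A_i).\]
The classes with $|A_i|<\theta(|A|+|B|)/k$ contribute at most $\theta(|A|+|B|)|B|$ to $\sum|S_x\cap B|$.

For any other class, cut $T_i$ into at most $\lceil k/\theta\rceil$ pieces of size at most $|A_i|$. Apply Proposition \ref{p:ind}, with exponent $s$, to $A_i$ and each piece, and take unions. By \eqref{e:union} we obtain sets $B_x\subseteq T_i$ with
\[\Lambda_x(B_x)\le\lceil k/\theta\rceil^2CM^2(\beta_0n)^s=\lceil k/\theta\rceil^2Cn^{-\kappa s^2/2}L,\qquad\sum_{x\in A_i}|B_x|\ge\eta|A_i||T_i|-\frac{|T_i|}{|A_i|}\omega(A_i).\]
Replace $B_x$ by $B_x\cap S_x$, losing at most $\theta|B|$ points, and set $B_x=\emptyset$ for all other $x\in A$. Summing over the classes gives
\begin{equation}\label{e:onebox}
\eta\sum_{x\in A^*}|S_x\cap B|\le\sum_{x\in A}|B_x|+3\theta(|A|+|B|)|B|+\frac k\theta\cdot\frac{|B|\,\omega(A)}{|A|+|B|}.
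\end{equation}

A solution of \eqref{e:quad} has $b_v(x,p_1)+b_v(x,p_2)=b_v(x,p_3)+b_v(x,p_4)$. So if $p_1\in S_x$, then one of $p_2,p_3,p_4$ lies in $S_x(v,\tau/3)$. Lemma \ref{l:weak}, applied to $B_x\setminus W_x$, now gives
\[|B_x|\le|S_x\cap W_x|+o(1)\,|S_x(v,\tau/3)|,\]
uniformly in $x,v,\tau$. Summed over $x$ and integrated over $\tau$ and $v$, the right-hand side is $o(n^2H)$, by \eqref{e:weak}.

Finally, sum \eqref{e:onebox} over the boxes and integrate. Since $\int_{\tau_v(x)}^\infty|S_x(v,\tau)|\,d\tau=\sum_p\xi_v(x,p)$, the estimates \eqref{e:boxes} yield
\[\eta\sum_{x,p}\xi(x,p)\ll\theta n^2H+o(n^2H).\]
Here $\eta$ is fixed and $\theta$ is arbitrary.
\end{proof}

\subsection*{Equidistribution}
We make the next definitions for the coordinate $z$; each has a counterpart for $w$. For nonnegative reals, let $\oplus$ denote the maximum if $v$ is finite and the sum if $v$ is infinite.

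For $\beta\ge2/n$ and $a\in X\cup Y$, let $r_a=r_a(v,\beta)$ be the largest $r\le1$ such that at most $\beta n$ points $a'\in X\cup Y$ satisfy $|z_a-z_{a'}|_v<r$. Then
\begin{equation}\label{e:radii}
r_a\le r_{a'}\oplus|z_a-z_{a'}|_v,\qquad\int\log\frac1{r_a}\,dv\ll\frac{H+h(a)}\beta.
\end{equation}
The first bound is the triangle inequality. For the second, if $r_a<1$ then at least $\beta n/2$ other points lie within distance $r_a$, so $\log(1/r_a)\le\frac2{\beta n}\sum_{a'\ne a}\log^+(1/|z_a-z_{a'}|_v)$.

For $p\in Y$, let $T_p(\beta)$ be the sum of
\[\E_x\int\log^+\frac{r_p(v,\beta)}{|z_x-z_p|_v}\,dv\]
and its counterpart for $w$. It is nondecreasing in $\beta$, and $\E_pT_p(\beta)\ll H$. By pigeonholing we can fix $\beta=\beta_0^{5^j}$, with $1\le j\le J$, so that $\E_p(T_p(\beta)-T_p(\beta^5))\ll H/J$. Put $R=\lceil\beta^{-2}\rceil$. Our choice of $\kappa$ gives
\begin{equation}\label{e:R}
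\beta^5\ge n^{-s/25},\qquad R\le2n^{2s/125}.
\end{equation}

Say that $p$ is \emph{near} $x$ at $v$ if $|z_x-z_p|_v<r_x$, or if the same holds for $w$. At most $2\beta n$ points are near a given pin at a given place. We collect all error terms in the \emph{costs}
\begin{align*}
c(p)&=\E_x\xi(x,p)+T_p(\beta)-T_p(\beta^5)+\beta(H+h(p)),\\
c(x,p)&=c(p)+\xi(x,p)+\int(\tau_v(x)+\iota_v)\1_{p\text{ near }x\text{ at }v}\,dv.
\end{align*}
By Proposition \ref{p:small}, the bound \eqref{e:tau} and $\beta=o(\beta_0)$,
\begin{equation}\label{e:cost}
\E_{x,p}\,c(x,p)\ll H/J.
\end{equation}

For a finitely supported real measure $\nu$ of total mass zero on $\K\times(0,\infty)$, define its \emph{energy} by
\[\|\nu\|_v^2=-\iint g_v\,d\nu\,d\nu,\qquad g_v\big((z,\rho),(z',\rho')\big)=\log\big(|z-z'|_v\oplus\rho\oplus\rho'\big).\]
The energy is nonnegative. Indeed, let $k(y)=\1_{y\le1}$ at finite places and $k(y)=e^{-y}$ at infinite ones. Then $\log y=\int_0^\infty(k(t)-k(ty))\,dt/t$. Moreover $k(t(|z-z'|_v\oplus\rho\oplus\rho'))=k(t|z-z'|_v)k(t\rho)k(t\rho')$ is a positive semidefinite kernel: its first factor is the indicator of an equivalence relation in one case, and has positive Fourier transform in the other. So $\|\cdot\|_v$ obeys the triangle and Cauchy--Schwarz inequalities.

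For $a\in X\cup Y$ put $\rho_a=\beta^{\iota_v}r_a$. For $F\subseteq X\cup Y$, let $\nu_F$ be the uniform probability measure on the pairs $(z_a,\rho_a)$, $a\in F$. The key lemma says that any two large sets of cheap points are distributed alike.

\begin{lemma}\label{l:equi}
For either coordinate and any $R$-element sets $F,F'\subseteq Y$,
\[\int\|\nu_F-\nu_{F'}\|_v^2\,dv\ll\max_{p\in F\cup F'}c(p).\]
\end{lemma}

As a consequence, an angle of large height cannot occur often among cheap points, even approximately.

\begin{lemma}\label{l:shift}
For every $\delta\in(0,1)$ there is $\delta'\in(0,1)$, depending only on $\delta$, with the following property. Let $x\in X$, $t\ge H+h(x)$ and $\alpha\in\K^*$. Let $\{p_1,\dots,p_R\}$ and $\{q_1,\dots,q_R\}$ be $R$-element subsets of $\{p\in Y:h(p)\le t,\ c(x,p)\le\delta't\}$. If $h(\alpha_x(p_j,q_j)/\alpha)\le\delta't$ for all $j$, then $h(\alpha)<\delta t$.
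\end{lemma}

\subsection*{Proof of Proposition \ref{p:up}}
Put $\delta_1=\delta'(\delta)$ and $\delta_2=\min(\delta_1,\delta'(\delta_1/2))$. For a pin $x$, consider the \emph{scales} $t=2^i(H+h(x))$ with $0\le i\le1+\log_2n$, and the sets
\[Y_{x,t}=\{p\in Y\setminus W_x:\ h(p)\le t,\ c(x,p)\le\delta_2t\}.\]
Call $p,q\in Y_{x,t}$ \emph{neighbours} if $h(\alpha_x(p,q))\le\delta_1t/2$, allowing $p=q$. Call $p$ \emph{crowded} if it has at least $R$ neighbours. If $p$ and $q$ are both crowded, apply Lemma \ref{l:shift} to $R$ neighbours of each, with $\alpha=\alpha_x(p,q)$. It gives
\begin{equation}\label{e:crowd}
h(\alpha_x(p,q))<\delta t.
\end{equation}

Let $B$ be the set of uncrowded points of $Y_{x,t}$. We claim that $\Lambda_x(B)\le3R^2$. Take $f\ge0$ on $B$ with $\sum f(p)^2\le1$, and let $r(\alpha)=\sum_{\alpha_x(p,q)=\alpha}f(p)f(q)$. The sum of $r(\alpha)$ over $h(\alpha)\le\delta_1t/2$ is a sum over pairs of neighbours, so it is at most $R$. These $\alpha$ thus contribute at most $R^2$ to $\sum r(\alpha)^2$. For any other $\alpha$, the pairs in $B\times B$ with $\alpha_x(p,q)=\alpha$ form a bipartite graph. Its degrees are less than $R$, as points with the same direction are neighbours. By Lemma \ref{l:shift} it has no matching of size $R$. So it has at most $2R^2$ edges, and $r(\alpha)^2\le2R^2\sum_{\alpha_x(p,q)=\alpha}f(p)^2f(q)^2$. Summing over $\alpha$ proves the claim.

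Let $Z_x$ be the set of points which are uncrowded at some scale. Lemma \ref{l:weak} with $B'=Y$, together with \eqref{e:R} and $L\ge n^{s/2}$, gives
\[|Z_x|\ll(\log n)^3RL^{-1/2}n\ll\beta_0^2n.\]

We now average $h(\alpha_x(p,q))$ over all triples. Let $t$ be the least scale with $h(p),h(q)\le t$. It exists because all heights are at most $nH$, and
\[h(\alpha_x(p,q))\ll t\le H+h(x)+2h(p)+2h(q).\]
Every triple falls under one of four cases.
\begin{enumerate}
\item One of $p,q$ lies in $W_x$. By \eqref{e:weak} these triples contribute $o(H)$ to $U$.
\item One of $c(x,p),c(x,q)$ exceeds $\delta_2t$. By \eqref{e:cost} these contribute $O(H/(\delta_2J))$.
\item One of $p,q$ lies in $Z_x$. Use $h(\alpha_x(p,q))\le\int\tau_v(x)\,dv+\xi(x,p)+\xi(x,q)$. By \eqref{e:tau} and Proposition \ref{p:small} these contribute $O(\beta_0H)+o(H)=o(H)$.
\item Both $p$ and $q$ are crowded points of $Y_{x,t}$. By \eqref{e:crowd} these contribute $O(\delta H)$.
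\end{enumerate}
Thus $U\ll\delta H$ once $J\ge1/(\delta\delta_2)$. \qed

\subsection*{Conclusion of the proof of Theorem \ref{t:main}}
For a small enough absolute $\delta$, and the corresponding $J$, Propositions \ref{p:low} and \ref{p:up} contradict each other. This proves Proposition \ref{p:ind}. To apply it we need a weight.

\begin{lemma}\label{l:part}
For every $\eta>0$ there is $M$ with the following property. Every nonempty finite point set $X_0$ has a subset $X$ with $|X|\ge|X_0|/M$, carrying a weight $\omega$ with $\omega(X)\le\eta|X|^2/2$, such that one of the following holds.
\begin{enumerate}
\item $(X,Y,\omega)$ is $M$-admissible for every $Y$ disjoint from $X$.
\item $X$ lies on a circle $\Gamma_0$, and $(X,Y,\omega)$ is $M$-admissible for every $Y$ disjoint from $\Gamma_0$.
\end{enumerate}
\end{lemma}

We may assume that $\epsilon<1$, that $N$ is large, and that $m=|P\setminus\Gamma|$ for a circle $\Gamma$ containing the most points of $P$. Take $\eta,C$ from Proposition \ref{p:ind} with $s=\epsilon$, and $M$ from Lemma \ref{l:part}. Implied constants may now depend on $\epsilon$. By Cauchy--Schwarz, every nonempty $B\subseteq P\setminus\{x\}$ satisfies
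\begin{equation}\label{e:cs}
2|A_x(P)|+1\ge|B|^4/\|\1_B\|_x^4.
\end{equation}

Suppose first that $m\ge N/2$. Apply Lemma \ref{l:part} to any $\lfloor N/2\rfloor$ points of $P$. Let $Y$ consist of $|X|$ points of $P\setminus X$ in case (1), and of $P\setminus\Gamma_0$ in case (2). Proposition \ref{p:ind} gives a pin $x$ and a set $B$ with $|B|\gg N$ and $\|\1_B\|_x^4\ll N^\epsilon|B|^2$. By \eqref{e:cs}, $|A_x(P)|\gg N^{2-\epsilon}$.

Now suppose that $m<N/2$. Here we use the order along $\Gamma$, in the spirit of \cite{SZ}. Apply Lemma \ref{l:part} to $P\setminus\Gamma$. Let $Y$ be $P\cap\Gamma$, less the at most two points on $\Gamma_0$ in case (2). Cover $Y$ by $k\ll N/m$ disjoint closed arcs $I_1,\dots,I_k$ of $\Gamma$, each containing between $1$ and $|X|$ of its points. Apply Proposition \ref{p:ind} to $X$ and each $Y\cap I_i$, and average over the pins. We obtain a pin $x$ and sets $B_i\subseteq Y\cap I_i$ with $\Lambda_x(B_i)\ll m^\epsilon$, whose union $B$ has $|B|\gg N$.

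Since $x\notin\Gamma$, the map $p\mapsto u(x,p)$ is continuous and at most two-to-one on $\Gamma$. So the images of the $I_i$ are closed arcs of the unit circle which cover each point at most twice. The same is true of their rotations by a given $\alpha$. Two arcs meet only if one contains the initial point of the other. Hence $\alpha_x$ takes the value $\alpha$ on at most $4k$ of the sets $B_i\times B_j$. By Cauchy--Schwarz and H\"older,
\[\|\1_B\|_x^4\le4k\sum_{i,j}\|\1_{B_i}\|_x^2\|\1_{B_j}\|_x^2\ll km^\epsilon|B|^2.\]
By \eqref{e:cs}, $|A_x(P)|\gg Nm^{1-\epsilon}$. \qed

\section{Proof of Theorem \ref{t:unc}}
By Theorem \ref{t:main} we may assume that $N$ is large and that a line or circle $\Gamma$ contains at least $N/2$ points of $P$. We choose two pins $x,y\in P$, and let $\theta_x(t),\theta_y(t)$ be the direction angles from them to a point of $\Gamma$ with parameter $t$.

If $\Gamma$ is a circle, take it to be $\{(\cos t,\sin t)\}$. As $P$ is not exceptional, after a rotation it contains $x=(a,0)$ with $a>0$ and $a\ne1$. Let $y\in P\cap\Gamma$. Away from $y$ we have $\theta_y'=1/2$ and
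\[\frac{\theta_x'}{\theta_y'}=1+\frac{1-a^2}{1-2a\cos t+a^2}.\]
If $\Gamma$ is a line, take it to be $\{(t,0)\}$. Then $P\setminus\Gamma$ contains distinct points $x=(a,b)$ and $y=(c,d)$ which are not mirror images, so $(a,b^2)\ne(c,d^2)$. Here $\theta_y'\ne0$ and
\[\frac{\theta_x'}{\theta_y'}=\frac bd\cdot\frac{(t-c)^2+d^2}{(t-a)^2+b^2}.\]

In both cases the ratio is nonconstant, and removing $O(1)$ points from $\Gamma$ leaves $O(1)$ arcs on which it is nonzero and strictly monotone. One of these arcs contains $\Omega(N)$ points of $P$. On it $\theta_x=f(\theta_y)$, with $f$ strictly convex or strictly concave. Let $B$ be the set of values of $\theta_y$ at these points. Each direction angle varies by less than $2\pi$, so
\[|B-B|\le4|A_y(P)|+3,\qquad|f(B)-f(B)|\le4|A_x(P)|+3.\]
Theorem \ref{th:conv} completes the proof. \qed

\section{Proof of Lemmata}\label{s:lem}

\begin{proof}[Proof of Lemma \ref{l:point}]
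We use the fact that the roots and the suitably scaled factors of a nonzero polynomial of bounded degree, with coefficients of height $O(h_1+1)$, have height $O(h_1+1)$ \cite[Section 1.6]{BG}.

If the component is $\C^2$, take pairs of roots of unity. If it is a curve, it lies in the zero set of a nonzero member $G$ of the family, and one coordinate, say the first, is nonconstant on it. For all but finitely many roots of unity $\zeta$, the curve has a point $(\zeta,y)$ and $G(\zeta,\cdot)\not\equiv0$. Then $h(y)\ll h_1+1$.

If the component is a point, choose $O(1)$ members spanning the family. Their greatest common divisor does not vanish at the point, since the point is isolated. After dividing by it, we can find two coprime integer combinations with bounded coefficients. The coordinates of the point are roots of their two resultants.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:one}]
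This is a variant of the equidistribution of numbers of small height, as in \cite{Bi}. Choose $x,x'\in X$ and $p,q\in Y'$ at random, and let $\gamma=\alpha_x(p,q)/\alpha_{x'}(p,q)$. Then $\E h(\gamma)\le2U(Y')$, and by \eqref{e:sep} we have $\gamma=1$ with probability $o(1)$.

At an infinite place $v$, let $\phi_v$ be the argument of $\gamma$ and let $\chi(x,p)=u(x,p)/|u(x,p)|_v$. For $k\ge1$,
\[\E\cos k\phi_v=\E_{x,x'}\Big|\E_p\big(\chi(x,p)\overline{\chi(x',p)}\big)^k\Big|^2\ge0.\]
We claim that $\E\cos\phi_v\ge c_1$ for an absolute $c_1>0$. Take twelve real linear forms whose kernels cut $\C$ into sectors of angle $\pi/12$. Composing them with $z$ and $w$ gives $24$ real functions $\ell$ on the points. For each $\ell$, the sets $\{p:\ell(p)<\ell(x)\}$ are nested as $x$ varies. Sorting the pins by the approximate sizes of these sets gives $O(1)$ classes such that, for $x,x'$ in one class, all $24$ comparisons agree for $99\%$ of the $p$. For those $p$, the arguments of $\chi(x,p)$ and $\chi(x',p)$ differ by at most $\pi/6$. So the inner mean, for $k=1$, has modulus at least $1/2$. Two random pins share a class with probability $\Omega(1)$, which proves the claim.

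Let $0<\rho<1$ and $y_v=|\log|\gamma|_v|$. At finite places $\log|1-\gamma|_v\le y_v$. At infinite places, the identity $|1-\rho e^{i\phi}|^2=(1-\rho)^2+\rho|1-e^{i\phi}|^2$ and Bernoulli's inequality give
\[|1-\gamma|_v\le|1-e^{i\phi_v}|+e^{y_v}-1\le|1-\rho e^{i\phi_v}|\,\rho^{-1/2}e^{y_v/(1-\rho)}.\]
If $\gamma\ne1$, the product formula for $1-\gamma$ therefore yields
\[\int_{v\mid\infty}\sum_{k\ge1}\frac{\rho^k}k\cos k\phi_v\,dv=-\int_{v\mid\infty}\log|1-\rho e^{i\phi_v}|\,dv\le\frac12\log\frac1\rho+\frac{2h(\gamma)}{1-\rho}.\]
If $\gamma=1$, the left-hand side is $-\log(1-\rho)$. Taking expectations,
\[\rho c_1\le\frac12\log\frac1\rho+\frac{4U(Y')}{1-\rho}+o(1).\]
Now fix $\rho$ close enough to $1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:weak}]
Fix $x$. Suppose that $Y_0\subseteq Y$ has $\Lambda=\Lambda_x(Y_0)>L$, and let $f$ attain this maximum. Give each solution of \eqref{e:quad} the mass $\Lambda^{-1}\prod f(p_i)$. This defines a probability measure $\pi_f$. By Lagrange multipliers and symmetry, each of its four marginals is $\mu_f=f^2$. For any sets $B,B'$ and $j\in\{2,3,4\}$, H\"older's inequality gives
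\begin{gather}
\pi_f(p_1\in B,\ p_j\in B')\le\Lambda^{-1/2}\|f\1_B\|_x\|f\1_{B'}\|_x\le\big(\Lambda_x(B)/L\big)^{1/4}\big(\mu_f(B)\mu_f(B')\big)^{1/2},\label{e:h1}\\
\mu_f(B)\le\Lambda^{-1/4}\|f\1_B\|_x=\pi_f(B^4)^{1/4}.\label{e:h2}
\end{gather}

Put a unit mass at each point of $Y$. While the support $Y_0$ of the remaining mass has $\Lambda_x(Y_0)>L$, take $f$ as above and subtract the largest possible multiple $a_f\mu_f$. The support shrinks each time, and by \eqref{e:counter} the process ends with a support of size $o(n)$. Thus $\sum a_f\mu_f\le1$ everywhere, with equality at all but $o(n)$ points, and $\sum a_f\le n$. Let $\pi=\sum a_f\pi_f$, and define
\[W_x=\big\{p\in Y:\ \pi(p_1=p,\ p_2,p_3,p_4\preceq p)<1/\log n\big\},\]
where $\preceq$ is the order on $Y$.

Every quadruple has a largest entry, and the symmetries of $\pi$ act transitively on the four positions. Hence $\pi(W_x^4)\le4n/\log n$. By \eqref{e:h2} and H\"older's inequality,
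\[|W_x|\le o(n)+\sum a_f\mu_f(W_x)\le o(n)+n^{3/4}\pi(W_x^4)^{1/4}=o(n).\]
For $B,B'$ as in the lemma, \eqref{e:h1} and Cauchy--Schwarz give
\[\frac{|B|}{\log n}\le\sum_{j=2}^4\pi(p_1\in B,\ p_j\in B')\le3\big(\Lambda_x(B)/L\big)^{1/4}\big(|B||B'|\big)^{1/2}.\]
Rearranging completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:pack}]
Each $S_x(v,\tau)$ is the union of a set $\{p:|z_x-z_p|_v>\lambda|w_x-w_p|_v\}$, with $\lambda>0$, and a similar set with $z,w$ exchanged. We claim that sets of one such form have $O(l^6)$ traces on any $l$ points.

At an infinite place, squaring shows that they are cut out by half-spaces in the six real coordinates given by $z_p,w_p,|z_p|^2,|w_p|^2$. At a finite place, let $p^*$ be one of the $l$ points minimising $r=|z_x-z_{p^*}|_v$. Then $|z_x-z_p|_v=\max(r,|z_{p^*}-z_p|_v)$ for all $l$ points. Define $p^{**}$ and $r'$ in the same way for $w$. Given $p^*$ and $p^{**}$, the trace is determined by the signs of $O(l)$ affine functions of $(\log r,\log r',\log\lambda)$. This leaves $O(l^2\cdot l^3)$ possibilities and proves the claim.

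So the sets $S_x(v,\tau)$ have $O(l^{12})$ traces. We finish with Dudley's argument \cite{Du}. If $k\geq2$ of them pairwise differ on more than $\theta|B|$ points of $B$, then $l=\lceil2\theta^{-1}\log k\rceil$ random points of $B$ distinguish them all with positive probability. Hence $k\ll(\theta^{-1}\log k)^{12}$, which bounds $k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:equi}]
We treat $z$; the proof for $w$ is symmetric. Let $F=\{p_1,\dots,p_R\}$, choose pins $x_1,\dots,x_R$ independently at random, and let $Q$ be the set of them. Consider the L\"owner determinant
\[\mathcal L_F=\det\Big(\frac{w_{x_i}-w_{p_j}}{z_{x_i}-z_{p_j}}\Big)_{i,j\le R}.\]
We show that it is usually nonzero, bound it at every place, and apply the product formula.

\emph{An identity.} Let $\mathcal V$ be the $2R\times2R$ determinant of the values of the functions $z^k$ and $wz^k$, $0\le k<R$, at the points $p_j$ and $x_i$. Classically,
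\begin{equation}\label{e:low}
\mathcal V=\pm\mathcal L_F\prod_{i,j}(z_{x_i}-z_{p_j}).
\end{equation}
To see this, put $\Pi_j(z)=\prod_{k\ne j}(z-z_{p_k})$ and pass to the basis $\Pi_j(z)$, $(w-w_{p_j})\Pi_j(z)$. This multiplies $\mathcal V$ by $\pm\Delta(F)^2$, where $\Delta$ is the Vandermonde determinant in $z$. The new matrix is block triangular. Its diagonal blocks have determinants $\pm\Delta(F)^2$ and $\mathcal L_F\prod(z_{x_i}-z_{p_j})$.

\emph{Nonvanishing.} Changing the model only rescales the rows of $\mathcal L_F$, so here we may use the true coordinates. Suppose that $f_0(z)+f_1(z)\bar z$ vanishes on $F$, where the polynomials $f_0,f_1$ have degree less than $R$ and are not both zero. Then $f_1\ne0$, and some point of $F$ is not a root of $f_1$. The zeros which are not roots of $f_1$ satisfy $\bar z=\varphi(z)$, with $\varphi=-f_0/f_1$. They are thus fixed points of $\bar\varphi\circ\varphi$, where $\bar\varphi$ has the conjugate coefficients. There are at most $R^2$ of these unless $\bar\varphi\circ\varphi$ is the identity. In that case $\varphi$ has degree one, and the zeros are fixed by an anti-M\"obius involution. So they lie on a circle, which meets $F$.

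By \eqref{e:sep}, in either case $f_0(z)+f_1(z)\bar z$ vanishes at no more than $n^{3/4}+R^2+R$ pins. The rows of $\mathcal V$ coming from $F$ are independent. Add the rows of $x_1,x_2,\dots$ one at a time. At each stage some nonzero function of the above form vanishes at all previous points, and the new row is independent of the previous ones unless this function also vanishes at the new pin. By \eqref{e:R}, the probability that $\mathcal L_F=0$ is $O(Rn^{-1/4})=o(1)$.

\emph{First bound.} Expanding the determinant and using the definition of $b_v$, we have $\log|\mathcal L_F|_v\le\Phi_v$, where
\[\Phi_v=\sum_i\big(\tau_v(x_i)+\log\langle w_{x_i}\rangle_v\big)+\sum_{i,j}\xi_v(x_i,p_j)+\iota_vR\log R\ \ge\ 0.\]

\emph{Second bound.} Here we use the familiar device of smearing point charges to make their energy positive, as in \cite{FRL}. Assume $\mathcal L_F\ne0$, so that the $x_i$ are distinct. Laplace expansion gives
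\[\mathcal V=\sum_I\pm\Delta(I)\Delta(I^c)\prod_{a\in I}w_a,\]
where $I$ runs over the $R$-element subsets of $F\cup Q$ and $I^c$ is the complement. Write $g_{ab}=g_v((z_a,\rho_a),(z_b,\rho_b))$. Then $\log|z_a-z_b|_v\le g_{ab}$ and $\log\rho_a\le g_{aa}$. Let $\varepsilon_a=\pm1$ according as $a\in I$ or not, and let $\varepsilon'_a=\pm1$ according as $a\in F$ or not. Then
\begin{align*}
\log|\Delta(I)\Delta(I^c)|_v-\sum_{i,j}g_{x_ip_j}
&\le\frac14\sum_{a\ne b}(1+\varepsilon_a\varepsilon_b)g_{ab}-\frac14\sum_{a\ne b}(1-\varepsilon'_a\varepsilon'_b)g_{ab}\\
&=-\frac{R^2}4\|\nu_I-\nu_{I^c}\|_v^2-\frac{R^2}4\|\nu_F-\nu_Q\|_v^2-\frac12\sum_ag_{aa}.
\end{align*}
We drop the first term on the right. With $d_{ij}=|z_{x_i}-z_{p_j}|_v$, the first part of \eqref{e:radii} gives
\[g_{x_ip_j}-\log d_{ij}\le\log^+(r_{p_j}/d_{ij})+3\beta\iota_v.\]
Let $\mathcal G_v$ be the event that $|z_{x_i}-z_p|_v\ge r_p(v,\beta^5)$ for all $i$ and all $p\in F\cup F'$. Its probability is $1-O(R^2\beta^5)=1-o(1)$, uniformly in $v$. On $\mathcal G_v$, the above estimates and \eqref{e:low} give
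\[\log|\mathcal L_F|_v\le\Psi_v-\frac{R^2}4\|\nu_F-\nu_Q\|_v^2,\]
where
\[\Psi_v=\sum_{a\in F\cup Q}\log\frac{\langle w_a\rangle_v}{\rho_a}+\sum_{i,j}\Big(\log^+\frac{r_{p_j}(v,\beta)}{d_{ij}}-\log^+\frac{r_{p_j}(v,\beta^5)}{d_{ij}}\Big)+\iota_v(2R+3\beta R^2)\ \ge\ 0.\]

\emph{The product formula.} Use the second bound on $\mathcal G_v$ and the first off it. Whenever $\mathcal L_F\ne0$ we obtain
\[\frac{R^2}4\int\1_{\mathcal G_v}\|\nu_F-\nu_Q\|_v^2\,dv\le\int\big(\Phi_v+\Psi_v-\log|\mathcal L_F|_v\big)\,dv=\int(\Phi_v+\Psi_v)\,dv.\]
By \eqref{e:tau}, \eqref{e:radii} and $R\ge\beta^{-2}$, the right-hand side has expectation $O(R\sum_{p\in F}c(p))$. The same holds for $F'$, with the same random pins. Finally,
\[\|\nu_F-\nu_{F'}\|_v^2\le2\|\nu_F-\nu_Q\|_v^2+2\|\nu_{F'}-\nu_Q\|_v^2.\]
The left-hand side is not random. For each $v$, with probability at least $1/2$ the event $\mathcal G_v$ holds and $\mathcal L_F\mathcal L_{F'}\ne0$. Taking expectations proves the lemma.
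\end{proof}

\begin{proof}[Proof of Lemma \ref{l:shift}]
Let $F,F'$ be the two sets, and let $\E_j$ denote the mean over $j$. Put
\[\lambda_v=\big|\log|\alpha|_v\big|,\qquad\varepsilon_{j,v}=\big|\log|\alpha_x(p_j,q_j)/\alpha|_v\big|.\]
Let $m_{j,v}$ be the largest of the four numbers $|\log|z_x-z_p|_v|$ and $|\log|w_x-w_p|_v|$ with $p\in\{p_j,q_j\}$. Then $\int\varepsilon_{j,v}\,dv\le2\delta't$, while $\int m_{j,v}\,dv$ and $\int\lambda_v\,dv$ are $O(t)$.

Let $k$ be a large integer. We truncate logarithms at $\ell_v=A(\lambda_v+\iota_v)$, for a suitable $A\in\{2^{k+1},2^{k+2},\dots,2^{2k}\}$. The sum of $\ell_v\1[m_{j,v}>\ell_v/2]$ over these $k$ values of $A$ is at most $4m_{j,v}$. So we can fix $A$ with
\[\E_j\int\ell_v\1[m_{j,v}>\ell_v/2]\,dv\ll t/k.\]
Call $j$ \emph{bad} at $v$ if $m_{j,v}>\ell_v/2$, or if $p_j$ or $q_j$ is near $x$ at $v$. We have $\lambda_v\le\varepsilon_{j,v}+2\tau_v(x)+\xi_v(x,p_j)+\xi_v(x,q_j)$. So the assumption on the costs gives
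\begin{equation}\label{e:bad}
\E_j\int\ell_v\1[j\text{ bad at }v]\,dv\ll t/k+A\delta't.
\end{equation}

Let $\nu$ have mass $1$ at $(z_x,e^{-\ell_v})$ and mass $-1$ at $(z_x,e^{\ell_v})$. Its energy is $2\ell_v$ at a finite place and $2\log\cosh\ell_v\le2\ell_v$ at an infinite one. For $p\in Y$ and $d=|z_x-z_p|_v$, put
\[\phi^z(p)=\ell_v+\int g_v\big(\cdot,(z_p,\rho_p)\big)\,d\nu=\ell_v+\log\frac{d\oplus\rho_p\oplus e^{-\ell_v}}{d\oplus\rho_p\oplus e^{\ell_v}}.\]
Then $|\phi^z|\le\ell_v$, and Cauchy--Schwarz for the energy gives
\[\big|\E_j(\phi^z(p_j)-\phi^z(q_j))\big|\le\sqrt{2\ell_v}\,\|\nu_F-\nu_{F'}\|_v.\]
By Lemma \ref{l:equi} and Cauchy--Schwarz in $v$, the right-hand side has integral $O(t\sqrt{A\delta'})$. Define $\phi^w$ in the same way.

Suppose that $j$ is not bad at $v$, and let $p\in\{p_j,q_j\}$. Then $|\log d|\le\ell_v/2$ and $r_x\le d$, so $r_p\le d\oplus d$ by \eqref{e:radii}. Hence $\phi^z(p)=\log d$ at a finite place. At an infinite place $\phi^z(p)=\log d+O(\beta+e^{-\ell_v/2})$, and $e^{-\ell_v/2}\le1/k$. Therefore
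\[\log|\alpha|_v=\phi^z(p_j)-\phi^z(q_j)-\phi^w(p_j)+\phi^w(q_j)+O\big(\varepsilon_{j,v}+\iota_v(\beta+1/k)\big).\]
For bad $j$ the same equation holds with error $O(\ell_v)$. Average over $j$, take absolute values and integrate. By \eqref{e:bad} and $t\ge1$,
\[h(\alpha)\ll\big(\sqrt{A\delta'}+A\delta'+1/k+\beta\big)t.\]
Recall that $A\le4^k$ and $\beta=o(1)$. Choosing first $k$ and then $\delta'$ in terms of $\delta$ gives $h(\alpha)<\delta t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:part}]
Let $r$ be a large integer and $M=4r+2$. The polynomial partitioning theorem \cite[Theorem 4.1]{GK} gives a nonzero real polynomial of degree at most $r$ such that each connected component of the complement of its zero set, called a cell, contains $O(|X_0|/r^2)$ points of $X_0$.

Suppose that at least half of $X_0$ lies in the cells. Let $X$ be this part, and put $\omega(x,x')=M$ if $x,x'$ share a cell and $\omega(x,x')=0$ otherwise. Then $\omega(X)\ll|X|^2/r$, which is as required for large $r$. A circle through a pin meets the zero set in at most $2r$ points, so it visits at most $M/2$ cells. By Cauchy--Schwarz, a set $A$ of at least $M$ pins on it has $\omega(A)\ge M(2|A|^2/M-|A|)\ge|A|^2$. So (1) holds.

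Otherwise some irreducible complex factor of the polynomial vanishes on a set $X\subseteq X_0$ with $|X|\ge|X_0|/(2r)$. Put $\omega=0$. If this factor defines a circle $\Gamma_0$, then any other circle contains at most two pins, and (2) holds. If not, then every circle contains at most $2r<M$ pins by B\'ezout's theorem, and (1) holds.
\end{proof}

\end{document}
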